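\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,a4wide}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\hV}{\widehat{\mathbb V}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\z}{\mathfrak z}
\newcommand{\hz}{\hat{\mathfrak z}}
\newcommand{\gok}{\mathfrak k}
\newcommand{\gol}{\mathfrak l}
\newcommand{\gon}{\mathfrak n}
\newcommand{\gop}{\mathfrak p}
\newcommand{\gom}{\mathfrak m}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\Res}{Res}
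\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Sugawara operators for all simple Lie algebras:\\ a construction with two singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a closed formula, uniform in the Dynkin type, for generators of the Feigin--Frenkel centre of every simple Lie algebra, including $F_4$, $E_6$, $E_7$ and $E_8$. The formula comes from the affine Lie algebra with two singularities, and it computes the parallel transport of an oper between the two points. As an application we prove, for every simple group, that an oper on the projective line with trivial monodromy and real singular points is totally positive between consecutive singular points.
\end{abstract}

\section*{Introduction}

Fix a simple Lie algebra $\g$ over $\C$, with exponents $d_1,\dots,d_\ell$ and Langlands dual $\g^L$. Let $\V$ be the vacuum module of the affine Lie algebra at the critical level, and let $\z=\V^{\g[t]}$. Feigin and Frenkel \cite{FF} proved that $\z$ is the ring of functions on $\g^L$-opers on the disc. In particular, $\z$ is freely generated by $\ell$ vectors of degrees $d_j+1$ together with their derivatives. Such vectors are said to form a \emph{complete set of Segal--Sugawara vectors}. They give rise to the centre of the enveloping algebra, to the quantum Hitchin and Gaudin Hamiltonians, and to the shift of argument algebras.

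The theorem of Feigin and Frenkel does not exhibit these vectors. For $\mathfrak{sl}(2)$ the quadratic Sugawara vector is enough, and Fortuna, Lombardo, Maffei and Melani \cite{FLMM} used a variant of it to write down the centre of the affine algebra with two singularities. Their description of the centre was extended to all $\g$ and to any number of singularities in \cite{Ca,CaM}, where $\z$ is taken as an input. Complete sets have been found one type at a time: in type $A$ by Chervov, Talalaev and Molev \cite{CT,ChM}, in types $B$, $C$, $D$ by Molev \cite{Mo}, and in type $G_2$ by Molev, Ragoucy and Rozhkovskaya \cite{MRR}. Yakimova \cite{Ya} obtained different formulas in these cases. To our knowledge there has been no uniform formula, and no explicit complete set for $F_4$, $E_6$, $E_7$ or $E_8$. We show that working with two singularities solves this problem for all $\g$.

Choose distinct $x,y\in\C$ and expand $u=(t-y)/(t-x)$ in powers of $t^{-1}$. For a positive root $\alpha$, with $\mathfrak{sl}(2)$-triple $(e_\alpha,\alpha^\vee,f_\alpha)$, and for $k\in\Z$, put
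\begin{equation}\label{eq:Rak}
R_{\alpha,k}=\sum_{m\ge0}\frac{(-1)^m\,(f_\alpha u^{k})^m\,(e_\alpha u^{-k})^m}{m!\,(\rho(\alpha^\vee)+1)\cdots(\rho(\alpha^\vee)+m)} .
\end{equation}
Let $\lambda$ be a dominant coweight and let $a$ be a generic point of the fundamental alcove. List the pairs $(\alpha,k)$ with $1\le k\le\alpha(\lambda)$ as $(\gamma_1,k_1),\dots,(\gamma_N,k_N)$, in the order in which the segment from $a$ to $a+\lambda$ meets the hyperplanes $\alpha=k$. We define
\begin{equation}\label{eq:S}
S^\lambda(x,y)=\exp(\lambda\otimes\log u)\,R_{\gamma_N,k_N}\cdots R_{\gamma_1,k_1}\vac .
\end{equation}
Its component $S^\lambda_m(x,y)$ of degree $m$ is a finite sum, and we write $S_m^\lambda=S_m^\lambda(1,0)$.

On the side of opers, let $M(x,y)$ be the parallel transport from $y$ to $x$ in the irreducible $\g^L$-module of highest weight $\lambda$. Let $\tau_\lambda(x,y)$ be its matrix entry from the highest to the lowest weight, divided by the value of the same entry for the trivial oper.

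\begin{theorem*}[Theorems \ref{thm:central}, \ref{thm:identification} and \ref{thm:generators}]
All the vectors $S_m^\lambda(x,y)$ belong to $\z$, and the Feigin--Frenkel isomorphism sends $S^\lambda(x,y)$ to $\tau_\lambda(x,y)$.

Let $\lambda$ be the fundamental coweight of an end node of the Dynkin diagram, chosen to be a spin node in type $D$ and the end of a longest arm in type $E$. Then the vectors $S^\lambda_{d_j+1}$ form a complete set of Segal--Sugawara vectors. In type $D_\ell$ with $\ell$ even, where the degree $\ell$ occurs twice, one uses both spin nodes in that degree.
\end{theorem*}

For the smallest coweights the formula becomes very short. Let $\Pi$ be the projection of $\V$ onto its $\g$-invariants, and let $T$ be the translation operator. In types $A$, $B$, $C$, $D$, $E_6$ and $E_7$ one can take $\lambda$ minuscule, and then
\begin{equation}\label{eq:minuscule}
S_m^\lambda=\frac1{m!}\,\Pi\,(T+\lambda t^{-1})^m\vac .
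\end{equation}
In types $G_2$, $F_4$ and $E_8$ one can take the coroot $\theta^\vee$ of the highest root. Writing $h^\vee$ for the dual Coxeter number, one then has
\begin{equation}\label{eq:theta}
S^{\theta^\vee}(x,y)=\Pi\,\exp(\theta^\vee\otimes\log u)\sum_{m\ge0}\frac{(-1)^m\,(f_\theta u)^m(e_\theta u^{-1})^m}{m!\;h^\vee(h^\vee+1)\cdots(h^\vee+m-1)}\,\vac .
\end{equation}

\medskip

The segment from $0$ to $\lambda$ is symmetric about its midpoint. In a Gaudin model with real parameters this symmetry forces $S^\lambda(x,y)$ to act by a positive operator, and we obtain the following consequence.

\begin{theorem*}[Theorem \ref{thm:totalpositivity}]
Consider a $\g^L$-oper on $\PP^1$ with trivial monodromy, whose singularities are regular and real. Let $I$ be an arc of $\PP^1(\R)$ containing no singular point. Then the flags defined by the oper at any two distinct points of $I$ are opposite, and the flags at any ordered triple of points of $I$ form a positive triple.
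\end{theorem*}

For $\mathfrak{sl}(n)$ this is Eremenko's disconjugacy conjecture, proved by Karp and Purbhoo \cite{KP} by means of positive operators in the group algebra of the symmetric group. Types $B$, $C$ and $G_2$ reduce to that case. The types $D$, $E$ and $F$ appear to be new.

\medskip

Several ingredients come from earlier work. The series \eqref{eq:Rak} are the factors of the extremal projector of Asherova, Smirnov and Tolstoy \cite{AST,Zh}. On finite-dimensional modules, their products along a translation are specialisations of the dynamical difference operators of Tarasov and Varchenko \cite{TV}, which Etingof and Varchenko \cite{EV} derived from the affine dynamical Weyl group. The principle that opers arise from Hecke modifications of the vacuum module is due to Beilinson and Drinfeld \cite{BD}. Our proof that \eqref{eq:S} is central uses only the formula for the extremal projector. The Feigin--Frenkel theorem enters in the comparison with $\tau_\lambda$, from which we deduce completeness. The application to real opers also uses Rybnikov's theorem \cite{Ry} on the Gaudin spectrum.

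Section \ref{sec:prelim} contains the algebraic properties of the operators $R_{\alpha,k}$. In Section \ref{sec:centre} we prove centrality. Section \ref{sec:opers} characterises the functions $\tau_\lambda$, and Section \ref{sec:positive} proves positivity on finite-dimensional modules. In Section \ref{sec:FF} we identify $S^\lambda$ with $\tau_\lambda$ and extract generators, and in Section \ref{sec:real} we treat opers with real singularities.

\section{Algebraic preliminaries}\label{sec:prelim}

Let $\h$ be a Cartan subalgebra of $\g$, with real form $\h_\R$ spanned by the coroots. We write $\Phi$ for the root system, $\alpha_i$ for the simple roots, $\omega_i\in\h$ for the fundamental coweights and $\rho$ for half the sum of the positive roots. Thus $\rho(\alpha^\vee)$ is a positive integer for $\alpha>0$, and $\rho(\theta^\vee)=h^\vee-1$. We denote by $V^\mu$ the irreducible $\g$-module of dominant highest weight $\mu$. The root vectors are normalised so that every finite-dimensional module has a positive Hermitian form with $e_\alpha^\dagger=f_\alpha$.

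\subsection{The completed vacuum module}

For an invariant form $\kappa$ on $\g$ we use the bracket
\[
[X\varphi,Y\psi]=[X,Y]\varphi\psi+\kappa(X,Y)\Res(\varphi'\psi),
\]
where $\Res$ is the coefficient of $t^{-1}$. The critical level $\kappa_c$ is $-\frac12$ times the Killing form, so that
\begin{equation}\label{eq:crit}
\kappa_c(a,\cdot)=-\sum_{\beta>0}\beta(a)\beta\qquad(a\in\h).
\end{equation}
At every level we identify the vacuum module with $\V=U(t^{-1}\g[t^{-1}])$. It is graded by $\deg(Xt^{-n})=n$, and $T$ is the derivation given by $T(Xt^{-n})=nXt^{-n-1}$. Let $\hV=\prod_n\V_n$, with the product topology. The elements of $\g((t^{-1}))$ act on $\hV$ by continuous operators. The action of $\g[[t^{-1}]]$ does not depend on $\kappa$, and it makes $\hV$ an inverse limit of finite-dimensional modules.

Fix $x\ne y$. We have $\log u=\sum_{n\ge1}(x^n-y^n)t^{-n}/n$, and for $a\in\h$ we put $u^a=\exp(a\otimes\log u)$. For a root vector $X_\beta$, and for $H\in\h$ and $\psi\in\C[t]$, the bracket gives
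\begin{equation}\label{eq:conj}
u^a(X_\beta\varphi)u^{-a}=X_\beta\,\varphi u^{\beta(a)},\qquad [H\psi,u^a]=\kappa(H,a)\big(\psi(x)-\psi(y)\big)u^a .
\end{equation}

By a \emph{loop module} we mean an inverse limit of finite-dimensional $\g[u^{\pm1}]$-modules carrying compatible actions $\lambda\mapsto u^\lambda$ of the coweight lattice, where $u^\lambda$ commutes with $\h[u^{\pm1}]$ and satisfies the first identity in \eqref{eq:conj}. The space $\hV$ is a loop module.

\subsection{Extremal projectors}

For an $\mathfrak{sl}(2)$-triple $(e,h,f)$ and $b\in\C\setminus\Z_{<0}$, set
\[
R(b)=\sum_{m\ge0}r_mf^me^m,\qquad r_m=\frac{(-1)^m}{m!\,(b+1)\cdots(b+m)} .
\]
We write $R_\beta(b)$ when the triple belongs to a root $\beta$.

Let $\gok$ be a reductive Lie algebra with half-sum of positive roots $\rho_\gok$. An ordering $\beta_1,\dots,\beta_r$ of its positive roots is \emph{normal} if $\{-\beta_1,\dots,-\beta_{i-1},\beta_i,\dots,\beta_r\}$ is a positive system for every $i$. For a weight $\nu$ we put
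\[
\mathsf R(\nu)=R_{\beta_r}(\nu(\beta_r^\vee))\cdots R_{\beta_1}(\nu(\beta_1^\vee)).
\]

\begin{theorem}[\cite{AST,Zh}]\label{thm:AST}
Let $\eta$ be dominant integral. On the weight space of weight $\eta$ of a finite-dimensional $\gok$-module, $\mathsf R(\eta+\rho_\gok)$ is the projection onto the highest weight vectors along the other isotypic components.
\end{theorem}

The next lemma is a form of the known relation between extremal projectors and dynamical Weyl groups (compare \cite{EV,Kh}).

\begin{lemma}\label{lem:compression}
Suppose that $\nu(\beta^\vee)$ is a positive integer for every positive root $\beta$ of $\gok$. On the zero weight space of a finite-dimensional $\gok$-module $E$, the operator $\mathsf R(\nu)$ does not depend on the normal ordering. It is self-adjoint and positive semidefinite for every positive Hermitian form with $e_\beta^\dagger=f_\beta$.
\end{lemma}

\begin{proof}
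The weight $\eta=\nu-\rho_\gok$ is dominant integral. Let $L$ be the irreducible module with highest weight vector $v_\eta$, and let $w\in E$ have weight zero. We claim that the component of $\mathsf R(\nu)(w\otimes v_\eta)$ along $E\otimes v_\eta$ is $\mathsf R(\nu)w\otimes v_\eta$. Both assertions then follow from Theorem \ref{thm:AST} applied to $E\otimes L$, because the projection in that theorem is orthogonal.

Let $L_i=U(\bigoplus_{j\le i}\gok_{-\beta_j})v_\eta$. The Poincar\'e--Birkhoff--Witt theorem, applied to the positive system in the definition of a normal ordering, shows that $L_{i-1}$ is stable under $e_{\beta_i}$. It also gives $L_i=\sum_m f_{\beta_i}^mL_{i-1}$. Hence the first $i$ factors of $\mathsf R(\nu)$ send $w\otimes v_\eta$ into $E\otimes L_i$.

A nonempty sum of roots $\beta_j$ with $j<i$ is never a multiple of $\beta_i$. Therefore the $i$-th factor produces a component along $E\otimes v_\eta$ only from the previous component $w'\otimes v_\eta$. Finally, the component of $f_{\beta_i}^me_{\beta_i}^m(w'\otimes v_\eta)$ along $E\otimes v_\eta$ is $(f_{\beta_i}^me_{\beta_i}^mw')\otimes v_\eta$. The claim follows by induction on $i$.
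\end{proof}

\subsection{Products along galleries}

The \emph{wall} $(\alpha,k)$ is the hyperplane $\alpha=k$ in $\h_\R$. Let $A_0$ be the fundamental alcove, on which $0<\alpha<1$ for all $\alpha>0$. For two alcoves we write $A\le B$ if $\lfloor\alpha(A)\rfloor\le\lfloor\alpha(B)\rfloor$ for all $\alpha>0$. In this case a minimal gallery from $A$ to $B$ crosses each separating wall $(\alpha,k)$ once, in the direction of increasing $\alpha$. We denote by $R(B,A)$ the product of the corresponding operators $R_{\alpha,k}$, with the first wall on the right.

For $a\in\h_\R$ we put
\[
\gol_a=\h\oplus\bigoplus_{\beta(a)\in\Z}\g_\beta u^{-\beta(a)}\ \subset\ \g[u^{\pm1}].
\]
This is a reductive Lie algebra, whose positive roots correspond to the walls through $a$.

\begin{lemma}\label{lem:gallery}
The following identities hold on the zero weight space of a loop module.
\begin{enumerate}[a)]
\item $R(B,A)$ does not depend on the minimal gallery. In particular $R(C,B)R(B,A)=R(C,A)$ for $A\le B\le C$.
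\item $u^\lambda R(B+\lambda,A+\lambda)u^{-\lambda}=R(B,A)$ for every coweight $\lambda$.
\item $R(A_0,-A_0)$ is the projection $\Pi$ onto the $\g$-invariants.
\end{enumerate}
\end{lemma}

\begin{proof}
Two minimal galleries with the same ends differ by moves around faces of codimension two. If $a$ is a generic point of such a face, the move exchanges the two normal orderings of the positive roots of $\gol_a$. Thus a) follows from Lemma \ref{lem:compression} with $\gok=\gol_a$ and $\nu=\rho$. Part b) follows from \eqref{eq:conj}, and c) from Theorem \ref{thm:AST}.
\end{proof}

For a dominant coweight $\lambda$ we define
\[
Q_\lambda=u^\lambda R(A_0+\lambda,A_0),
\]
so that $S^\lambda(x,y)=Q_\lambda\vac$. By Lemma \ref{lem:gallery} we have $Q_{\lambda+\lambda'}=Q_\lambda Q_{\lambda'}$. Moreover, for a $\g$-invariant vector $v$,
\begin{equation}\label{eq:Qv}
Q_\lambda v=u^\lambda R(A_0+\lambda,-A_0)\,v=\Pi\,u^\lambda R(\lambda-A_0,-A_0)\,v .
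\end{equation}
In particular, $Q_\lambda$ preserves the space of $\g$-invariants.

\begin{remark}
Formula \eqref{eq:Qv} implies \eqref{eq:minuscule} and \eqref{eq:theta}. The walls separating $-A_0$ from $\lambda-A_0$ are the $(\alpha,k)$ with $0\le k<\alpha(\lambda)$. Those with $k=0$ can be crossed first, and their operators fix $\vac$. If $\lambda=\theta^\vee$, the only remaining wall is $(\theta,1)$. If $\lambda$ is minuscule, no wall remains. In that case, for $y=0$, we have $u^\lambda\vac=e^{x(T+\lambda t^{-1})}\vac$, since both sides satisfy the same differential equation in $x$.
\end{remark}

\section{The vectors $S^\lambda(x,y)$ are central}\label{sec:centre}

\subsection{Singular vectors for two singularities}

Expansion at infinity embeds $K=\C[t,(t-x)^{-1},(t-y)^{-1}]$ in $\C((t^{-1}))$. On $K$, the map $\Res$ is the sum of the residues at $x$ and at $y$. Hence $\hV$ is a module over the affine algebra with two singularities of \cite{FLMM}, with the singularities placed at $x$ and $y$. In this section the level $\kappa$ is arbitrary unless stated otherwise.

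For $a\in\h_\R$, let $\gop_a\subset\g\otimes K$ be the span of the elements $X_\beta\varphi$, with $\beta\in\Phi\cup\{0\}$ and $X_\beta\in\g_\beta$, such that
\[
\ord_y\varphi\ge-\beta(a)\quad\text{and}\quad\ord_x\varphi\ge\beta(a).
\]
Let $\gon_a$ be the ideal of $\gop_a$ defined by the strict inequalities. Taking leading coefficients at $x$ and at $y$ gives an isomorphism
\begin{equation}\label{eq:levi}
\gop_a/\gon_a\simeq\gol_a\oplus\gol_a,
\end{equation}
under which the subalgebra $\gol_a\subset\gop_a$ maps to the diagonal. The cocycle vanishes on $\gop_a\times\gon_a$.

If $a$ lies in an alcove $A$, then $\gol_a=\h$. In this case the algebras depend only on $A$, and we denote them by $\gop_A$ and $\gon_A$.

\begin{definition}
A vector $v\in\hV$ is \emph{$A$-singular of weight} $\Lambda\in\h^*$ if $\gon_Av=0$ and
\[
(H\psi)v=\Lambda(H)\big(\psi(y)-\psi(x)\big)v\qquad\text{for all }H\in\h,\ \psi\in\C[t].
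\]
\end{definition}

Such a vector is killed by the constant subalgebra $\h$. The algebra $\gop_{A_0}$ consists of the elements of $\g[t]$ whose values at $y$ and at $x$ lie in the positive and in the negative Borel subalgebra, respectively. Thus $\vac$ is $A_0$-singular of weight zero.

\begin{lemma}\label{lem:wall}
Let $A\le B$ be adjacent alcoves separated by the wall $(\alpha,k)$, and let $a$ be a generic point of their common face. Let $v$ be $A$-singular of weight $\Lambda$, and suppose that
\[
b=\Lambda(\alpha^\vee)-1-\kappa(a,\alpha^\vee)
\]
is not a negative integer. Form $R(b)$ with $e=e_\alpha u^{-k}$ and $f=f_\alpha u^k$. Then $R(b)v$ is $B$-singular of weight $\Lambda-\alpha$.
\end{lemma}

\begin{proof}
The space $\hV^{\gon_a}$ is closed and contains $v$. By \eqref{eq:levi}, it carries continuous actions of two commuting $\mathfrak{sl}(2)$-triples $(e_x,h_x,f_x)$ and $(e_y,h_y,f_y)$, with $e=e_x+e_y$ and $f=f_x+f_y$. The central term in $h_x=[e_x,f_x]$ is
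\[
\kappa(e_\alpha,f_\alpha)\Res_x\big((u^{-k})'u^k\big)=k\,\kappa(e_\alpha,f_\alpha)=\kappa(a,\alpha^\vee).
\]
Modulo $\gon_a$, the algebra $\gon_A$ is spanned by $e_x,f_y$, and $\gon_B$ is spanned by $f_x,e_y$. The hypothesis therefore gives
\[
e_xv=f_yv=0,\qquad h_xv=-(b+1)v,\qquad h_yv=(b+1)v .
\]
It follows that $e^mv=e_y^mv$, and hence
\[
f_xe^mv=fe^mv+m(b+m)e^{m-1}v .
\]

Put $v'=R(b)v$. Since $m(b+m)r_m=-r_{m-1}$ and $f_x$ commutes with $f$, we get
\[
f_xv'=\sum_{m\ge0}r_mf^{m+1}e^mv-\sum_{m\ge1}r_{m-1}f^me^{m-1}v=0 .
\]
The operators $f^me^m$ and $e^mf^m$ agree on vectors of weight zero in finite-dimensional modules, so they agree on $v$. The same computation, with $e$ and $f$ exchanged and $x$ and $y$ exchanged, then gives $e_yv'=0$.

Next, $h_xf^m=f^mh_x-2mf^{m-1}f_x$, so
\[
h_xv'=-(b+1)v'-2\sum_{m\ge1}m\big(r_mf^me^m-r_{m-1}f^{m-1}e^{m-1}\big)v=(1-b)v' .
\]
Thus the eigenvalue of $h_x$ increases by $2$. The vector $v'$ is still killed by $\h$, and the elements $H\psi$ with $\alpha(H)=0$ commute with $R(b)$. Hence $v'$ has weight $\Lambda-\alpha$.
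\end{proof}

\subsection{The critical level}

Fix a minimal gallery from $A_0$ to $A_0+\lambda$. For $\kappa$ near $\kappa_c$, let $S^{\lambda,\kappa}$ be the vector obtained from \eqref{eq:S} by replacing the parameter $\rho(\alpha^\vee)$ in $R_{\alpha,k}$ with
\begin{equation}\label{eq:b}
\rho(\alpha^\vee)+k\,(\kappa_c-\kappa)(e_\alpha,f_\alpha).
\end{equation}
Its homogeneous components are rational functions of $\kappa$, regular at $\kappa_c$.

\begin{proposition}\label{prop:level}
At level $\kappa$, the vector $S^{\lambda,\kappa}$ is $A_0$-singular of weight $(\kappa_c-\kappa)(\lambda,\cdot)$.
\end{proposition}

\begin{proof}
Put $\Lambda_A=-\sum_{\beta>0}\lfloor\beta(A)\rfloor\beta$. We show by induction along the gallery that the partial product ending at the alcove $A$ is $A$-singular of weight $\Lambda_A$. This holds for $A=A_0$.

Let $A,B,\alpha,k,a$ be as in Lemma \ref{lem:wall}, so that $\Lambda_B=\Lambda_A-\alpha$. Define $\sigma(s)=s-\lfloor s\rfloor-\frac12$ for $s\notin\Z$, and $\sigma(s)=0$ for $s\in\Z$. This function is odd and periodic. By \eqref{eq:crit},
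\[
\tfrac12(\Lambda_A+\Lambda_B)=\kappa_c(a,\cdot)+\rho+\tfrac12\sum_{\beta\in\Phi}\sigma(\beta(a))\beta .
\]
Since $\alpha(a)\in\Z$, the last sum is invariant under the reflection $s_\alpha$, so it vanishes on $\alpha^\vee$. Hence
\[
\Lambda_A(\alpha^\vee)-1=\kappa_c(a,\alpha^\vee)+\rho(\alpha^\vee).
\]
The number $b$ of Lemma \ref{lem:wall} is therefore \eqref{eq:b}, which completes the induction.

At the end of the gallery the weight is $\Lambda_{A_0+\lambda}=\kappa_c(\lambda,\cdot)$. By \eqref{eq:conj}, the operator $u^\lambda$ conjugates $\gon_{A_0+\lambda}$ into $\gon_{A_0}$ and subtracts $\kappa(\lambda,\cdot)$ from the weight.
\end{proof}

\begin{theorem}\label{thm:central}
For every dominant coweight $\lambda$ and every $m$, the vector $S_m^\lambda(x,y)$ belongs to $\z$.
\end{theorem}

\begin{proof}
At the critical level, $S^\lambda(x,y)$ is killed by $\gop_{A_0}$, by Proposition \ref{prop:level}. It is killed by $\g$, by \eqref{eq:Qv}. Since $\gop_{A_0}+\g=\g[t]$, it is killed by every $Xt^n$ with $n\ge0$. These operators are homogeneous, so they kill each component.
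\end{proof}

\section{Opers}\label{sec:opers}

\subsection{The Feigin--Frenkel isomorphism}

The Cartan subalgebra of $\g^L$ is $\h^*$. Let $\gon^L$ be the positive nilpotent subalgebra of $\g^L$, and let $p_{-1}=\sum f_i^L$ be the sum of the negative Chevalley generators. Complete $p_{-1}$ to a principal triple with neutral element $2\rho$. Choose a real basis $p_1,\dots,p_\ell$ of the highest weight vectors of this triple in $\g^L$, with $p_j$ of principal degree $d_j$. We require the submodules generated by the $p_j$ to be orthogonal for the Killing form $(\ ,\ )$. The elements $h_j=(\ad p_{-1})^{d_j}p_j$ form a basis of $\h^*$.

An oper on the disc has a unique representative
\[
\nabla=\partial_t+p_{-1}+\sum_jc_j(t)p_j,\qquad c_j(t)=\sum_{n\ge0}c_{j,n}t^n,
\]
and we give $c_{j,n}$ the degree $d_j+1+n$. The trivial oper is the one with all $c_j=0$.

For polynomials $\varphi=(\varphi_1,\dots,\varphi_\ell)$ in $t$, there is a unique $\g^L$-valued series $\xi$ such that $(\xi,p_j)=\varphi_j$ and $[\xi,\nabla]$ takes values in the span of the $p_j$. Indeed, its components $\xi_k$ of principal degree $k$ are determined recursively by these pairings and by
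\begin{equation}\label{eq:recursion}
[p_{-1},\xi_{k+1}]\equiv-\xi_k'-\sum_jc_j[p_j,\xi_{k-d_j}]\pmod{p_1,\dots,p_\ell}.
\end{equation}
Let $\delta_\varphi$ be the derivation of $\C[c_{j,n}]$ defined by $\delta_\varphi\nabla=[\xi,\nabla]$. It is the Hamiltonian vector field of $\sum_j\Res(\varphi_jc_j)$ for the Drinfeld--Sokolov Poisson structure.

For $P\in\V$ we write $Y(P,s)$ for the associated field. Let $o:\V\to U(\g)$ be the anti-homomorphism with $o(Xt^{-n})=(-1)^{n-1}X$. For homogeneous $P$, the element $o(P)$ gives the action of the mode of degree zero of $Y(P,s)$ on the top component of a Weyl module. If $P$ is $\g$-invariant, then $o(P)$ is central.

\begin{theorem}[\cite{FF}; see {\cite[\S4.3 and Chapter 8]{Fr}} and \cite{FG}]\label{thm:FF}
There is an isomorphism of graded algebras $\z\simeq\C[c_{j,n}]$ with the following properties, where $P_j\in\z$ corresponds to $c_{j,0}$.
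\begin{enumerate}[a)]
\item The series $e^{sT}P_j$ corresponds to $c_j(s)$.
\item The isomorphism is Poisson. Explicitly, at level $(1+\varepsilon)\kappa_c$ the operator $\sum_j\Res_s\varphi_j(s)Y(P_j,s)$ on $\V$ vanishes for $\varepsilon=0$. Its derivative at $\varepsilon=0$ acts on $\z$ as a fixed nonzero multiple of $\delta_\varphi$.
\item The oper $\partial_t+p_{-1}-\mu/t$ has $c_j(t)=k_jt^{-d_j-1}$, where $k_j$ is the scalar by which $o(P_j)$ acts on $V^\mu$.
\end{enumerate}
\end{theorem}

We treat this isomorphism as an identification. Then $\hz=\prod_n\z_n$ is the ring of formal power series in the $c_{j,n}$, and we write $\gom$ for its maximal ideal. The derivations $\delta_\varphi$ extend to $\hz$ by continuity.

\subsection{The functions $\tau_\lambda$}

Let $v_\lambda$ be a highest weight vector of the irreducible $\g^L$-module of highest weight $\lambda$. For an operator $g$ on this module, let $\Delta_\lambda(g)$ be the coefficient of a fixed lowest weight vector in $gv_\lambda$.

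In each degree, the series $c_j(t)$ is a polynomial in $t$. Since $p_{-1}$ is nilpotent, the usual series of iterated integrals defines the parallel transport $M(x,y)$ of $\nabla$ from $y$ to $x$ as a matrix with entries in $\hz$. We set
\[
\tau_\lambda(x,y)=\frac{\Delta_\lambda(M(x,y))}{\Delta_\lambda(e^{(y-x)p_{-1}})}\ \in\ 1+\gom .
\]
The denominator is a nonzero multiple of $(x-y)^{2\rho(\lambda)}$. The numerator vanishes at least to this order on the diagonal, because each factor of an iterated integral lowers the principal degree by at most one. For a convergent oper, $\tau_\lambda$ is therefore holomorphic near $x=y=0$, and its components by degree are the terms of its Taylor series.

The embedding of the module of highest weight $\lambda+\lambda'$ in the tensor product gives $\tau_{\lambda+\lambda'}=\tau_\lambda\tau_{\lambda'}$. We may thus define $\tau_\nu=\prod_i\tau_{\omega_i}^{\alpha_i(\nu)}\in1+\gom$ for every $\nu\in\h$.

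\begin{lemma}\label{lem:linear}
The part of $\tau_\lambda(x,y)$ that is linear in the variables $c_{j,n}$ is
\[
-\sum_j\frac{h_j(\lambda)}{d_j!}\int_y^x\Big(\frac{(s-y)(x-s)}{x-y}\Big)^{d_j}c_j(s)\,ds .
\]
\end{lemma}

\begin{proof}
The linear part of $\Delta_\lambda(M(x,y))$ is $-\sum_j\int_y^xF_j(s)c_j(s)\,ds$, where
\[
F_j(s)=\Delta_\lambda\big(e^{(y-x)p_{-1}}\cdot e^{(s-y)\ad p_{-1}}(p_j)\big)=\Delta_\lambda\big(e^{(s-x)\ad p_{-1}}(p_j)\cdot e^{(y-x)p_{-1}}\big).
\]
This is a polynomial of degree at most $2d_j$. For $r<d_j$ the element $(\ad p_{-1})^rp_j$ lies in $\gon^L$, so $F_j$ vanishes to order $d_j$ at both $y$ and $x$. The coefficient of $(s-y)^{d_j}$ is $h_j(\lambda)\Delta_\lambda(e^{(y-x)p_{-1}})/d_j!$. These facts determine $F_j$.
\end{proof}

Let $\mathcal F$ be the space of those $\varphi$ for which each $\varphi_j$ is divisible by $(t-x)^{d_j+1}(t-y)^{d_j}$.

\begin{proposition}\label{prop:characterisation}
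Let $G\in1+\gom$. Suppose that there are $g_1,\dots,g_\ell\in\C$ such that
\begin{equation}\label{eq:primary}
\delta_\varphi G=\Big(\sum_jg_j\,\varphi_j^{(d_j)}(y)\Big)G\qquad\text{for all }\varphi\in\mathcal F .
\end{equation}
Then $G=\tau_\nu(x,y)$, for an element $\nu\in\h$ that depends only on the $g_j$.
\end{proposition}

\begin{proof}
For the trivial oper, the solution of \eqref{eq:recursion} is
\[
\xi=\sum_j\sum_{r=0}^{2d_j}(-1)^r\psi_j^{(r)}(\ad p_{-1})^{2d_j-r}p_j ,
\]
where $\psi_j$ is a fixed nonzero multiple of $\varphi_j$. Hence
\begin{equation}\label{eq:constant}
\delta_\varphi c_j(t)\equiv-\psi_j^{(2d_j+1)}(t)\pmod\gom .
\end{equation}

Let $\varphi\in\mathcal F$. For an arbitrary oper, induction on \eqref{eq:recursion} shows that for $k\le0$ the component $\xi_k$ vanishes at least to order $1-k$ at $x$ and to order $-k$ at $y$. It also shows that the coefficient of $(t-y)^{-k}$ does not involve the $c_j$. Therefore
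\[
\xi(x)\in\gon^L,\qquad \xi(y)\in\sum_j(-1)^{d_j}\psi_j^{(d_j)}(y)h_j+\gon^L .
\]
As $\delta_\varphi$ is an infinitesimal gauge transformation, we have $\delta_\varphi M=\xi(x)M-M\xi(y)$. It follows that
\[
\delta_\varphi\tau_\nu=-\Big(\sum_j(-1)^{d_j}\psi_j^{(d_j)}(y)\,h_j(\nu)\Big)\tau_\nu .
\]
The $h_j$ form a basis of $\h^*$, so there is exactly one $\nu$ for which $\tau_\nu$ satisfies \eqref{eq:primary}.

For this $\nu$, the series $G/\tau_\nu-1\in\gom$ is killed by all $\delta_\varphi$ with $\varphi\in\mathcal F$. Every $\ell$-tuple of polynomials occurs on the right of \eqref{eq:constant} for some $\varphi\in\mathcal F$. If $G/\tau_\nu-1$ were nonzero, its part of lowest order in the variables $c_{j,n}$ would thus be killed by all the derivatives $\partial/\partial c_{j,n}$. This is impossible, so $G=\tau_\nu$.
\end{proof}

\section{Positivity on finite-dimensional modules}\label{sec:positive}

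Let $E=E_1\otimes\dots\otimes E_n$ be a tensor product of finite-dimensional $\g$-modules. Points $z_1,\dots,z_n\in\PP^1\setminus\{0\}$ define an evaluation map $\ev:U(\g[t^{-1}])\to\End E$, and $\ev(\z)$ is the Gaudin algebra. Put $u_j=u(z_j)$. If $x,y$ are small, or if all $u_j$ are positive real numbers, then $E$ is a loop module, with $u^a=u_1^a\otimes\dots\otimes u_n^a$ for $a\in\h$.

\begin{lemma}\label{lem:taylor}
For $v\in E^\g$, the Taylor series of $Q_\lambda v$ at $x=y=0$ is $\sum_m\ev(S_m^\lambda(x,y))v$.
\end{lemma}

\begin{proof}
The function $u$ is a power series in $x/t$ and $y/t$. Hence \eqref{eq:S} can be computed in $\V[[x,y]]$, and $S^\lambda_m$ is homogeneous of degree $m$ in $x,y$. Since $v$ is invariant, the map $\V\to E$ given by $P\mapsto\ev(P)v$ commutes with $\g[t^{-1}]$, and therefore with $Q_\lambda$.
\end{proof}

In the rest of this section all $u_j$ are positive. For $a\in\h_\R$, the operator $u^a$ is then positive definite for the product Hermitian form. We work on the zero weight space of $E$. There, $R_{\alpha,0}$ is positive semidefinite by Lemma \ref{lem:compression}, and
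\begin{equation}\label{eq:untwist}
R_{\alpha,k}=u^{-a}R_{\alpha,0}u^a\qquad\text{whenever }\alpha(a)=k .
\end{equation}
It follows that $R_{\alpha,k}^\dagger=R_{\alpha,-k}$, and hence $R(B,A)^\dagger=R(-A,-B)$.

\begin{theorem}\label{thm:positive}
For every dominant coweight $\lambda$, the operator $Q_\lambda$ on $E^\g$ is self-adjoint and positive definite.
\end{theorem}

\begin{proof}
We first prove that it is positive semidefinite. Let $A_\pm$ be the alcoves containing $\lambda/2\pm\epsilon$, where $\epsilon$ is small and strictly dominant. Then $A_+=\lambda-A_-$ and $-A_0\le A_-\le A_+\le A_0+\lambda$. Put
\[
C=u^{\lambda/2}R(A_-,-A_0),\qquad D=u^{\lambda/2}R(A_+,A_-)u^{-\lambda/2}.
\]
By Lemma \ref{lem:gallery},
\[
C^\dagger=R(A_0,-A_-)u^{\lambda/2}=u^\lambda R(A_0+\lambda,A_+)u^{-\lambda/2}.
\]
Together with \eqref{eq:Qv}, this gives
\[
Q_\lambda v=C^\dagger DCv\qquad(v\in E^\g).
\]
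By \eqref{eq:untwist}, $D$ is the operator $\mathsf R(\rho)$ for the reductive subalgebra of $\g$ whose roots are even on $\lambda$. It is positive semidefinite by Lemma \ref{lem:compression}. Hence so is $Q_\lambda$, and
\begin{equation}\label{eq:kernel}
Q_\lambda v=0\iff DCv=0\iff R(A_+,A_0)v=0 .
\end{equation}

We now prove that there is no kernel. The operators $Q_{\omega_i}$ commute and are self-adjoint. Let $v\ne0$ be a common eigenvector, with eigenvalues $q_i\ge0$, and let $J=\{i:q_i=0\}$. It suffices to show that $J$ is empty.

Take first $\lambda=\theta^\vee$. All the walls separating $-A_0$ from $A_-$ pass through the origin, so $Cv=u^{\lambda/2}v$. Since $Dv=v$, we get
\[
\langle v,DCv\rangle=\langle v,u^{\lambda/2}v\rangle>0 .
\]
Thus $Q_{\theta^\vee}v\ne0$, and $J$ is a proper subset of the Dynkin diagram.

For a dominant alcove $A$ put $v_A=R(A,A_0)v$. By Lemma \ref{lem:gallery}, if $v_A=0$ and $A\le B$, then $v_B=0$. The same lemma gives
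\[
v_{A+\omega_i}=q_i\,u^{-\omega_i}v_A .
\]
Let $\Phi_J$ be the root system generated by $J$. Suppose that two dominant alcoves $A,B$ are adjacent along a wall $(\alpha,k)$ with $\alpha\notin\Phi_J$. Choose $i\notin J$ with $\alpha(\omega_i)\ne0$. There are points of $A$ and of $B$ that differ by a small multiple of $\omega_i$, so $A\le B+\omega_i$. If $v_A=0$, then $v_{B+\omega_i}=0$, and hence $v_B=0$. By symmetry, $v_A=0$ if and only if $v_B=0$. Consequently $v_A\ne0$ for every dominant alcove $A$ that is not separated from $A_0$ by a wall of $\Phi_J$.

Suppose that $J$ is nonempty. As a proper subdiagram, it has no component of type $G_2$, $F_4$ or $E_8$. It therefore contains a node $i$ such that $\alpha(\omega_i)\le1$ for all $\alpha\in\Phi_J$. For $\lambda=\omega_i$, no wall of $\Phi_J$ separates $A_+$ from $A_0$. Hence $v_{A_+}\ne0$, and \eqref{eq:kernel} gives $q_i\ne0$. This contradicts $i\in J$.
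\end{proof}

We also need the leading term of $Q_\lambda$ in the simplest case.

\begin{lemma}\label{lem:leading}
Let $E=(V^\mu)^*\otimes V^\mu$, with $u_1=s$ and $u_2=1$. Then $Q_\lambda$ acts on the line $E^\g$ by $s^{-\mu(\lambda)}$ times a polynomial in $s$ with nonzero constant term.
\end{lemma}

\begin{proof}
By construction, the eigenvalue is $s^{-\mu(\lambda)}$ times a Laurent polynomial. We must show that the latter has a finite nonzero limit as $s\to0^+$. Since $Q_{\lambda+\lambda'}=Q_\lambda Q_{\lambda'}$, we may assume that $\lambda$ is strictly dominant, so that $A_0\le\lambda-A_0$.

Take a generic segment from a point of $A_0$ near $0$ to a point of $\lambda-A_0$ near $\lambda$. Let $a_1,\dots,a_r$ be the points where it meets the walls, and let $\gamma_1,\dots,\gamma_r$ be the corresponding roots. For a unit vector $v\in E^\g$, formulas \eqref{eq:Qv} and \eqref{eq:untwist} give
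\[
\langle v,Q_\lambda v\rangle=\langle v,\,u^{\lambda-a_r}R_{\gamma_r,0}\,u^{a_r-a_{r-1}}\cdots R_{\gamma_1,0}\,u^{a_1}v\rangle .
\]
All the exponents are strictly dominant.

Let $w$ be a unit vector that is the product of a lowest weight vector of $(V^\mu)^*$ and a highest weight vector of $V^\mu$. For strictly dominant $a$, the operator $s^{\mu(a)}u^a$ tends, on the zero weight space, to the orthogonal projection onto $w$. The required limit is therefore
\[
|\langle v,w\rangle|^2\prod_i\langle w,R_{\gamma_i,0}w\rangle .
\]
Each $R_{\gamma,0}$ is positive semidefinite and fixes $v$, so $\langle w,R_{\gamma,0}w\rangle\ge|\langle v,w\rangle|^2>0$.
\end{proof}

\section{An explicit Feigin--Frenkel theorem}\label{sec:FF}

\subsection{The image of $S^\lambda(x,y)$}

\begin{lemma}\label{lem:field}
Let $P\in\V_{d+1}$ be $\g$-invariant. At any level, let $v\in\hV$ be $A_0$-singular of weight $\Lambda$. If the polynomial $\varphi(s)$ is divisible by $(s-x)^{d+1}(s-y)^d$, then
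\[
\Res_s\varphi(s)Y(P,s)\,v=\frac{\varphi^{(d)}(y)}{d!}\,o(P)(\Lambda)\,v,
\]
where $o(P)(\Lambda)$ is the scalar by which $o(P)$ acts on a highest weight vector of weight $\Lambda$.
\end{lemma}

\begin{proof}
Consider the vectors of $\hV$ killed by $\g\otimes(t-x)(t-y)\C[t]$. They form a module over $\g\oplus\g$, and we write $X_x$ and $X_y$ for the two actions of $X\in\g$. This module contains $v$, which is a highest weight vector of weight $\Lambda$ for the copy at $y$. The annihilation part of a current acts on the module by
\[
\sum_{n\ge0}(Xt^n)s^{-n-1}=\frac{X_x}{s-x}+\frac{X_y}{s-y}.
\]

The field $Y(P,s)$ is a sum of normally ordered products of derivatives of currents. In each product, all the annihilation parts stand to the right of all the creation parts. In each degree of $\hV$, the creation parts contribute polynomials in $s$. Hence every component of $Y(P,s)v$ is a rational function of $s$, whose only finite poles are at $x$ and $y$ and have order at most $d+1$. The coefficient of $(s-y)^{-d-1}$ comes from the terms with no creation part, and it equals $o(P)_y\,v$. The lemma follows on summing the residues.
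\end{proof}

\begin{theorem}\label{thm:identification}
For every dominant coweight $\lambda$ we have $S^\lambda(x,y)=\tau_\lambda(x,y)$ in $\hz$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:central}, the series $S^\lambda(x,y)$ lies in $\hz$, and its constant term is $1$. Let $\kappa=(1+\varepsilon)\kappa_c$ and $\varphi\in\mathcal F$. Proposition \ref{prop:level} and Lemma \ref{lem:field} give
\[
\sum_j\Res_s\varphi_j(s)Y(P_j,s)\,S^{\lambda,\kappa}=\sum_j\frac{\varphi_j^{(d_j)}(y)}{d_j!}\;o(P_j)\big(-\varepsilon\kappa_c(\lambda,\cdot)\big)\,S^{\lambda,\kappa}.
\]
The operator on the left and the scalar on the right both vanish for $\varepsilon=0$. We differentiate at $\varepsilon=0$ and use Theorem \ref{thm:FF} b). This shows that $S^\lambda(x,y)$ satisfies \eqref{eq:primary}, with constants $g_j$ that depend only on $\lambda$. By Proposition \ref{prop:characterisation}, there is a $\nu\in\h$, independent of $x$ and $y$, such that
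\begin{equation}\label{eq:nu}
S^\lambda(x,y)=\tau_\nu(x,y).
\end{equation}

It remains to prove that $\nu=\lambda$. Take $E=(V^\mu)^*\otimes V^\mu$, with $z_1=-1$ and $z_2=\infty$. The map $o$ is evaluation at $-1$ followed by the antipode. By parts a) and c) of Theorem \ref{thm:FF}, the algebra $\z$ therefore acts on $E$ through the oper
\[
\partial_t+p_{-1}-\frac{\mu}{t+1}=(t+1)^\mu\Big(\partial_t+\sum_i(t+1)^{\mu(\alpha_i^\vee)}f_i^L\Big)(t+1)^{-\mu}.
\]
The function $\Delta_{\omega_i}(M(x,y))$ is invariant under the unipotent gauge transformations that bring this oper to canonical form. Hence
\[
\tau_{\omega_i}(0,y)=(1+y)^{-\mu(\omega_i)}\pi_i(y)
\]
for a polynomial $\pi_i$. The value $\pi_i(-1)$ is a fixed linear combination of iterated integrals of the powers $(t+1)^{\mu(\alpha_k^\vee)}$ over $[-1,0]$. It is thus a rational function of $\mu$, and it equals $1$ for $\mu=0$. So all the $\pi_i(-1)$ are nonzero for a Zariski dense set of dominant weights $\mu$.

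For such a $\mu$, evaluate \eqref{eq:nu} on this oper with $x=0$, so that $u_1=1+y$. The left side is described by Lemmas \ref{lem:taylor} and \ref{lem:leading}. The logarithmic derivatives of both sides are rational functions of $y$, with residues $-\mu(\lambda)$ and $-\mu(\nu)$ at $y=-1$. Hence $\mu(\lambda)=\mu(\nu)$ for a dense set of $\mu$, and $\nu=\lambda$.
\end{proof}

\subsection{Complete sets of generators}

\begin{theorem}\label{thm:generators}
Let $\lambda$ be the fundamental coweight of an end node of the Dynkin diagram, chosen to be a spin node in type $D$ and the end of a longest arm in type $E$. Then the vectors $S^\lambda_{d_j+1}$ form a complete set of Segal--Sugawara vectors. In type $D_\ell$ with $\ell$ even, the two vectors of degree $\ell$ are understood to be $S_\ell^{\omega_{\ell-1}}$ and $S_\ell^{\omega_\ell}$.
\end{theorem}

\begin{proof}
The space of linear forms in the $c_{j,n}$ is a free graded $\C[T]$-module with basis $c_{1,0},\dots,c_{\ell,0}$. By Theorem \ref{thm:identification} and Lemma \ref{lem:linear}, the linear part of $S^\lambda_{d+1}$ is, modulo the image of $T$,
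\[
-\frac{d!}{(2d+1)!}\sum_{j:\,d_j=d}h_j(\lambda)\,c_{j,0}.
\]
Let $\h^*_d$ be the span of the $h_j$ with $d_j=d$. It suffices to show that no nonzero $h\in\h_d^*$ vanishes on all the coweights used in degree $d+1$. Indeed, the linear parts of our vectors and of their derivatives then form a basis of the space of linear forms.

The Casimir operator of the principal triple acts on $h\in\h_d^*$ by $d(d+1)$. Write $2\rho=\sum n_i\alpha_i$ and $h=\sum m_i\alpha_i$, so that $m_i=h(\omega_i)$. The eigenvalue equation reads
\begin{equation}\label{eq:casimir}
n_i\sum_k\alpha_k(\alpha_i^\vee)\,m_k=d(d+1)\,m_i\qquad\text{for all }i .
\end{equation}
Suppose that $h\ne0$ and that $m$ vanishes at the chosen end node. By \eqref{eq:casimir}, it vanishes along the whole arm, up to and including the branch node. If the diagram has no branch node this gives $h=0$, a contradiction.

Otherwise, the equation at the branch node shows that the values of $m$ at its other two neighbours are opposite. They are nonzero, for otherwise \eqref{eq:casimir} would again give $h=0$. One of these neighbours, say $i$, is an end node, so $d(d+1)=2n_i$.

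For $E_6$, $E_7$ and $E_8$ we have $2n_i=44$, $98$ and $272=16\cdot17$, respectively. None of these numbers is of the form $d(d+1)$ with $d$ an exponent of the corresponding algebra.

For $D_\ell$ we have $2n_i=\ell(\ell-1)$, so $d=\ell-1$. If $\ell$ is odd, $\h_d^*$ is spanned by $\alpha_{\ell-1}-\alpha_\ell$, which vanishes on neither spin coweight. If $\ell$ is even, we have just seen that $h$ does not vanish on the other spin coweight.
\end{proof}

\begin{remark}
Explicitly, a complete set for $E_6$ is given by \eqref{eq:minuscule} with $m=2,5,6,8,9,12$, and one for $E_7$ by the same formula with $m=2,6,8,10,12,14,18$. For $F_4$ one takes the components of \eqref{eq:theta} of degrees $2,6,8,12$, and for $E_8$ those of degrees $2,8,12,14,18,20,24,30$. The projection $\Pi$ is the finite product of Lemma \ref{lem:gallery} c).
\end{remark}

\section{Opers with real singularities}\label{sec:real}

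Let $G^L$ be the adjoint group of $\g^L$, with opposite Borel subgroups $B$ and $B_-$. In a horizontal trivialisation, the Borel reduction of an oper becomes a map $\psi$ from the curve to the flag variety $G^L/B$. The flags $\psi(x)$ and $\psi(y)$ are opposite exactly when $\Delta_{\omega_i}(M(x,y))\ne0$ for all $i$.

Following Fock and Goncharov \cite{FoG}, we call a triple of real flags \emph{positive} if it is conjugate under $G^L(\R)$ to $(B,\,n\cdot B,\,B_-)$, where $n$ is a totally positive element of the unipotent radical of $B_-$. We use two results of Lusztig \cite{Lu}. First, $e^{p_{-1}}$ is totally positive. Second, the positive triples form a union of connected components of the space of real triples of pairwise opposite flags.

\begin{theorem}\label{thm:totalpositivity}
Let $\chi$ be a $G^L$-oper on $\PP^1$ with trivial monodromy, whose singularities $z_1,\dots,z_n$ are regular and lie in $\PP^1(\R)$. Let $I\subset\PP^1(\R)$ be an open arc containing none of them. Then $\psi(x)$ and $\psi(y)$ are opposite for all distinct $x,y\in I$. In a suitable horizontal trivialisation, $\psi$ is real on $I$ and sends every ordered triple of distinct points to a positive triple.
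\end{theorem}

\begin{proof}
After shrinking $I$ around the points under consideration and making a real projective change of coordinate, we may assume that $0\in I\subset\R$ and that $\chi$ is regular at $\infty$.

Rybnikov \cite{Ry} proved that every oper on $\PP^1$ with regular singularities and trivial monodromy is a joint eigenvalue of the Gaudin algebra, acting on the highest weight vectors of a tensor product $E$ of irreducible finite-dimensional modules. The weights are determined by the residues of the oper. In our case the weight at infinity is zero. There is therefore a nonzero $v\in E^\g$ on which $\z$ acts through the Taylor expansion of $\chi$ at $0$.

By Lemma \ref{lem:taylor} and Theorem \ref{thm:identification},
\[
Q_\lambda v=\tau_\lambda(x,y)(\chi)\,v
\]
for small $x,y$. For $x,y\in I$ all the numbers $u_j=(z_j-y)/(z_j-x)$ are positive, and both sides are real analytic. The identity therefore holds on all of $I\times I$. Theorem \ref{thm:positive} now gives $\tau_\lambda(x,y)(\chi)>0$, which proves the first assertion.

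The proof of Theorem \ref{thm:generators} expresses the $c_{j,n}$ as polynomials with real coefficients in the Taylor coefficients of the $\tau_\lambda$. Hence $\chi$ has real coefficients, and $\psi$ can be taken real on $I$.

The set of ordered triples in $I$ is connected, and $\psi$ maps it to triples of pairwise opposite flags. It is thus enough to find one triple with positive image. Consider the points $\epsilon s_1<\epsilon s_2<\epsilon s_3$ and let $\epsilon\to0^+$. After the substitution $t=\epsilon s$ and conjugation by $\epsilon^\rho$, the oper $\chi$ tends to the trivial oper. The three flags then tend to three distinct points of the orbit of $B$ under the principal $\mathrm{PGL}_2(\R)$. This limit is conjugate to the positive triple $(B,\,e^{p_{-1}}\cdot B,\,B_-)$, so the triple is positive for small $\epsilon$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AST} {\sc Asherova, R.~M., Smirnov, Yu.~F., and Tolstoy, V.~N.} Description of a class of projection operators for semisimple complex Lie algebras. {\em Math. Notes 26} (1979).

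\bibitem{BD} {\sc Beilinson, A., and Drinfeld, V.} Quantization of Hitchin's integrable system and Hecke eigensheaves. Preprint.

\bibitem{Ca} {\sc Casarin, L.} A Feigin--Frenkel theorem with $n$ singularities. {\em Adv. Math. 434} (2023), 109335.

\bibitem{CaM} {\sc Casarin, L., and Maffei, A.} The factorizable Feigin--Frenkel center. arXiv:2501.09589.

\bibitem{ChM} {\sc Chervov, A., and Molev, A.} On higher order Sugawara operators. {\em Int. Math. Res. Not.} (2009).

\bibitem{CT} {\sc Chervov, A., and Talalaev, D.} Quantum spectral curves, quantum integrable systems and the geometric Langlands correspondence. arXiv:hep-th/0604128.

\bibitem{EV} {\sc Etingof, P., and Varchenko, A.} Dynamical Weyl groups and applications. {\em Adv. Math. 167} (2002).

\bibitem{FF} {\sc Feigin, B., and Frenkel, E.} Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras. In {\em Infinite analysis (Kyoto, 1991)}, World Scientific, 1992, pp.~197--215.

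\bibitem{FoG} {\sc Fock, V., and Goncharov, A.} Moduli spaces of local systems and higher Teichm\"uller theory. {\em Publ. Math. IH\'ES 103} (2006).

\bibitem{FLMM} {\sc Fortuna, G., Lombardo, D., Maffei, A., and Melani, V.} Local opers with two singularities: the case of $\mathfrak{sl}(2)$. arXiv:2012.01858.

\bibitem{Fr} {\sc Frenkel, E.} {\em Langlands correspondence for loop groups}. Cambridge University Press, 2007.

\bibitem{FG} {\sc Frenkel, E., and Gaitsgory, D.} Weyl modules and opers without monodromy. In {\em Arithmetic and geometry around quantization}, Birkh\"auser, 2010, pp.~101--121.

\bibitem{KP} {\sc Karp, S.~N., and Purbhoo, K.} Universal Pl\"ucker coordinates for the Wronski problem and positivity in real Schubert calculus. arXiv:2309.04645.

\bibitem{Kh} {\sc Khoroshkin, S.} Extremal projector and dynamical twist. {\em Theoret. Math. Phys. 139} (2004).

\bibitem{Lu} {\sc Lusztig, G.} Total positivity in reductive groups. In {\em Lie theory and geometry}, Birkh\"auser, 1994, pp.~531--568.

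\bibitem{Mo} {\sc Molev, A.} Feigin--Frenkel center in types $B$, $C$ and $D$. {\em Invent. Math. 191} (2013).

\bibitem{MRR} {\sc Molev, A., Ragoucy, E., and Rozhkovskaya, N.} Segal--Sugawara vectors for the Lie algebra of type $G_2$. {\em J. Algebra 455} (2016).

\bibitem{Ry} {\sc Rybnikov, L.} A proof of the Gaudin Bethe Ansatz conjecture. arXiv:1608.04625.

\bibitem{TV} {\sc Tarasov, V., and Varchenko, A.} Difference equations compatible with trigonometric KZ differential equations. {\em Int. Math. Res. Not.} (2000).

\bibitem{Ya} {\sc Yakimova, O.} Symmetrisation and the Feigin--Frenkel centre. {\em Compos. Math. 158} (2022).

\bibitem{Zh} {\sc Zhelobenko, D.~P.} Extremal projectors and generalized Mickelsson algebras over reductive Lie algebras. {\em Math. USSR-Izv. 33} (1989).

\end{thebibliography}

\end{document}
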